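\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}
\title{Global and local laws for non-Hermitian polynomials in random band matrices of arbitrarily slowly growing width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvalues of an arbitrary noncommutative polynomial in independent random band matrices and their adjoints on a lattice of any dimension. The matrices may be real or complex, Hermitian or not, and their entries need not have a density. Assuming only that the bandwidth $W$ tends to infinity, with no relation between $W$ and the volume, we prove that the eigenvalue distribution converges to the Brown measure of the polynomial in free variables. Away from finitely many curves the convergence holds down to the scale $W^{-c}$. The elliptic law and the law for products of band matrices follow for every diverging bandwidth.
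\end{abstract}

\section{Introduction}\label{s:1}
Let $\Lambda=\{1,\dots,L\}^d$ and $N=L^d$, and let $|i-j|$ be either the usual or the periodic sup-distance on $\Lambda$. A \emph{band profile} of width $W\le L$ is a symmetric matrix $(s_{ij})_{i,j\in\Lambda}$ such that
\begin{equation}\label{prof}
\sum_j s_{ij}=1,\qquad 0\le s_{ij}\le KW^{-d}\,\mathbf 1_{|i-j|\le W},\qquad s_{ij}\ge K^{-1}W^{-d}\ \text{ for } 0<|i-j|\le W/K.
\end{equation}
Here $K\ge1$ is fixed. Translation invariance is not required.

A \emph{random band matrix} (RBM) $Y$ with this profile has the entries
\begin{equation}\label{ent}
Y(i,j)=s_{ij}^{1/2}\xi_{ij}\quad(\text{real case}),\qquad Y(i,j)=s_{ij}^{1/2}(\xi_{ij}+\mathrm i\xi'_{ij})/\sqrt2\quad(\text{complex case}).
\end{equation}
For a non-Hermitian RBM this formula is used for all $i,j$. For a Hermitian RBM it is used above the diagonal, and $Y(i,i)=s_{ii}^{1/2}\xi_{ii}$. We take RBM $Y_1,\dots,Y_\nu$ with a common profile, each of any of these four kinds. All the real variables $\xi$ in their entries are independent and satisfy
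\begin{equation}\label{xi}
\E\xi=0,\qquad \E\xi^2=1,\qquad \E\xi^4\le K,\qquad \sup_x\PP\{|\xi-x|\le r\}\le W^Kr^{1/K}\quad (r>0).
\end{equation}
The last condition admits bounded densities, singular laws of Cantor type, and random signs smoothed on a scale which is any fixed negative power of $W$.

Fix a polynomial $p$ in noncommuting variables and put
\[
P_N=p(Y_1,Y_1^*,\dots,Y_\nu,Y_\nu^*),\qquad \mu_N=\frac1N\sum_{j=1}^N\delta_{\lambda_j(P_N)}.
\]
As $W\to\infty$, independent RBM become asymptotically free (see, e.g., \cite{Au,BBH}). It is therefore natural to compare $P_N$ with the operator $P_\infty$ in which the Hermitian $Y_k$ are replaced by semicircular elements and the others by circular elements, all $*$-free with respect to a trace $\tau$. The counterpart of $\mu_N$ is the Brown measure \cite{Br}
\[
\mu_\infty=\frac1{2\pi}\Delta U,\qquad U(z)=\tau(\log|z-P_\infty|).
\]
If $P_N$ is not normal, freeness alone does not give $\mu_N\to\mu_\infty$, since it does not control the smallest singular values of $z-P_N$.

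For full matrices ($W=L$) the convergence is well understood. The circular law \cite{TV}, the elliptic law \cite{NO} and the law for products \cite{OS} are particular cases, and the general statement was conjectured in \cite{BSS}. It was proved for quadratic polynomials in Ginibre matrices in \cite{CGH}, and for any degree in \cite{H:Gin}. Polynomials in GUE matrices were treated in \cite{CKMYZ}, and Wigner and iid matrices with bounded densities in \cite{H:adj}.

For RBM the results known to us concern the single polynomial $P_N=Y_1$. Here the circular law was first obtained when $W$ is a sufficiently large power of $N$ (see \cite{JJLO,Ti} and references therein). The restriction came from the available lower bounds on the least singular value, which are exponentially small in $N/W$. In dimension one it was recently removed by Han, for block tridiagonal matrices in \cite{H:block} and for periodic bands in \cite{H:opt}. We are not aware of such a result for $d\ge2$, or for a general non-normal polynomial in narrow RBM.

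Our two main theorems describe the global and the local behavior of $\mu_N$. In both of them $L\ge W$ is arbitrary.

\begin{theorem}\label{t:1}
Under the conditions (\ref{prof}) -- (\ref{xi}), for every $d$ and every polynomial $p$, the measure $\mu_N$ converges to $\mu_\infty$ weakly in probability as $W\to\infty$.
\end{theorem}

\begin{theorem}\label{t:2}
Under the same conditions there is a closed semialgebraic set $\Gamma\subset\mathbb C$ of dimension at most one, independent of $L$ and $W$, with the following property. For every closed disc $\mathcal D$ disjoint from $\Gamma$ there is $c>0$ such that, for large $W$, with probability at least $1-W^{-c}$
\begin{equation}\label{loc}
\Big|\int f\,d\mu_N-\int f\,d\mu_\infty\Big|\le W^{-c}\|\Delta f\|_\infty\qquad\text{for all } f\in C^2(\mathbb C)\text{ supported in }\mathcal D.
\end{equation}
\end{theorem}

Taking $f(z)=r^{-2}\varphi((z-z_0)/r)$, we see that $\mu_\infty$ describes the eigenvalues on all scales $r\gg W^{-c/4}$. Among the particular cases of Theorem \ref{t:1} are the following.
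\begin{itemize}
\item For Hermitian $Y_1,Y_2$ and $|\vartheta|<1$, the matrix $\sqrt{(1+\vartheta)/2}\,Y_1+\mathrm i\sqrt{(1-\vartheta)/2}\,Y_2$ obeys the elliptic law. With real $Y_1,Y_2$ this includes complex symmetric RBM.
\item The product of $\nu$ non-Hermitian RBM has the limiting density $(\pi\nu)^{-1}|z|^{2/\nu-2}$ in the unit disc.
\end{itemize}
The condition $W\to\infty$ cannot be dropped, since for bounded $W$ even the semicircle law fails. We do not treat purely atomic entries, such as unsmoothed random signs, and the exponent $c$ is not explicit.

The proof does not estimate the least singular value of $z-P_N$. After linearization, $\det(z-P_N)$ is a polynomial $\Phi(\xi)$ of bounded degree in the variables attached to any one site. Therefore, with high probability,
\begin{equation}\label{idea}
|\Phi(\xi)|\ge W^{-C|R|}\,|\Phi(x)|,
\end{equation}
where $x$ is obtained by giving the variables attached to a set $R$ of sites any \emph{complex} values of polynomial size. We take $R$ of density $W^{-\gamma}$ and use it in three ways. It cuts $\Lambda$ into boxes. It returns to each box the variance lost by cutting. Finally, it carries paths which realize a low rank perturbation removing all the small singular values of the box.

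The reduction to irreducible pencils is taken from \cite{H:Gin}. Splitting a band into pieces of length $W^{1+\gamma}$ was used, in connection with transfer matrices, in \cite{H:block}. Regularizing a determinant by an auxiliary perturbation goes back to \cite{Sn}; here the perturbation is produced by the entries of the matrix itself.

Section \ref{s:2} reduces the problem to irreducible linear pencils. Section \ref{s:3} deals with their regularized determinants. The values $x$ are constructed in Section \ref{s:4}. In Section \ref{s:5} we prove (\ref{idea}) and both theorems. The Appendix contains the resolvent estimate used in Section \ref{s:3}.

The letters $C,c,C_1,\dots$ stand for positive constants which do not depend on $L,W$ and may change from line to line. The width $W$ is always assumed to be large.

\section{Reduction to irreducible pencils}\label{s:2}
Write each non-Hermitian $Y$ as $(X+\mathrm iX')/\sqrt2$ with Hermitian $X,X'$. Together with the Hermitian $Y$'s, this gives Hermitian matrices $X_1,\dots,X_m$ such that $P_N$ is a polynomial in $X_k$, and $P_\infty$ is the same polynomial in free standard semicircular elements $x_1,\dots,x_m$. The vectors $(X_k(i,j))_{k=1}^m$ corresponding to different unordered pairs $\{i,j\}$ are independent and centered, and
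\begin{equation}\label{cov}
\E X_k(i,j)\overline{X_l(i,j)}=\delta_{kl}s_{ij}\quad(i\ne j),\qquad \E|X_k(i,j)|^4\le Cs_{ij}^2 .
\end{equation}
Put $\varepsilon_k=0$ if $X_k$ comes from a complex RBM. Otherwise define $\varepsilon_k=\pm1$ by $X_k^T=\varepsilon_kX_k$.

The entries $X_k(i,j)$, $X_k(j,i)$ are linear forms in the variables $\xi$ \emph{attached} to the pair $\{i,j\}$. We shall give these variables complex values. Inspection of the four kinds of RBM shows the following.

\smallskip\noindent
(V) \emph{Let $0<|i-j|\le W/K$. Any values of $X_k(i,j)$, $X_k(j,i)$, $k=1,\dots,m$, which are bounded by $W^C$ and satisfy $X_k(j,i)=\varepsilon_kX_k(i,j)$ whenever $\varepsilon_k\ne0$, are attained for some complex $\xi$ bounded by $W^{C'}$.}
\smallskip

For $A_1,\dots,A_m\in M_b(\mathbb C)$ set
\[
\cL(X)=1-\sum_kA_k\otimes X_k,\qquad F=(\Tr\otimes\tau)\log|\cL(x)|.
\]
Both theorems will be derived from the next statement.

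\begin{proposition}\label{p:main}
For any $A_1,\dots,A_m$ we have $F>-\infty$, and there is $c>0$ such that for large $W$
\begin{equation}\label{main}
\PP\big\{\big|N^{-1}\log|\det\cL(X)|-F\big|>W^{-c}\big\}\le W^{-c}.
\end{equation}
\end{proposition}

Recall that $(\Tr\otimes\tau)\log|\cdot|$ is additive on products, and that on a block triangular operator it equals the sum of its values on the diagonal blocks (see \cite{FK,Br}). A simultaneous similarity brings $A_1,\dots,A_m$ to a block triangular form whose diagonal blocks have no nontrivial common invariant subspaces. It thus suffices to prove (\ref{main}) for each diagonal block, and a zero block of size one is trivial. By Burnside's theorem we may assume that the matrices
\[
w(A)=A_{k_0}A_{k_1}\cdots A_{k_r},\qquad w=k_0k_1\dots k_r,\quad r\ge0,
\]
span $M_b(\mathbb C)$. Such a pencil is called \emph{irreducible}. Set also
$\tilde w(A)=\varepsilon_{k_0}\cdots\varepsilon_{k_r}A_{k_r}\cdots A_{k_0}$.

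\begin{lemma}\label{l:words}
Let the pencil be irreducible. After a simultaneous similarity of $A_1,\dots,A_m$, there is a linear map $Z\mapsto Z^\sharp$ of $M_b(\mathbb C)$ such that every pair $(Z,Z^\sharp)$ is a linear combination of the pairs $(w(A),\tilde w(A))$ with words of length at most $2b^2$, and one of the following holds:

(I) $Z^\sharp=0$ for all $Z$;

(II) $Z^\sharp=J^{-1}Z^TJ$ with a unitary $J=\pm J^T$, and $A_k^\sharp=\varepsilon_kA_k$ for all $k$.
\end{lemma}

\begin{proof}
The span $\mathcal A$ of all the pairs $(w(A),\tilde w(A))$ is an algebra with the product $(Z_1,Z_1')(Z_2,Z_2')=(Z_1Z_2,Z_2'Z_1')$. Its dimension is at most $2b^2$, so words of length at most $2b^2$ span it. Its first projection is onto. Hence $\{Z:(Z,0)\in\mathcal A\}$ is a two-sided ideal of $M_b(\mathbb C)$. If the ideal is nonzero, we get (I).

Otherwise the second projection is injective. Since $\dim\mathcal A\ge b^2$, both projections are bijective. So $\mathcal A$ is the graph of an anti-automorphism $\sharp$ with $A_k^\sharp=\varepsilon_kA_k$. In particular $A_k=0$ if $\varepsilon_k=0$, and $\sharp$ is an involution. By the Skolem--Noether theorem $Z^\sharp=J^{-1}Z^TJ$, and the involution property forces $J^T=\pm J$. Replacing $A_k$ by $V^{-1}A_kV$ replaces $J$ by $V^TJV$, which is unitary for a suitable $V$.
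\end{proof}

Extend $\sharp$ linearly to $M_b(\mathbb C)\otimes M_n(\mathbb C)$ by $(Z\otimes V)^\sharp=Z^\sharp\otimes V^T$.

\begin{lemma}\label{l:svd}
Let $M=\cL(X)$, where $X_k$ are $n\times n$ matrices with $X_k^T=\varepsilon_kX_k$ whenever $\varepsilon_k\ne0$. Suppose that $n_0$ singular values of $M$ do not exceed $\eta\le1$. Then there is $\Xi$ with $\operatorname{rank}\Xi\le n_0$ and $\|\Xi\|\le1$ such that
\[
|\det(M-\Xi-\Xi^\sharp)|=\prod_{\sigma_j(M)>\eta}\sigma_j(M).
\]
\end{lemma}

\begin{proof}
In the case (I), replace the small singular values by $1$ in the singular value decomposition of $M$. Call the result $M'$ and put $\Xi=M-M'$.

In the case (II) we have $M^\sharp=M$, i.e. $(J\otimes1)M$ is symmetric or antisymmetric. In the latter situation $b$ is even. By the Takagi or the Youla normal form (see \cite[Section 4.4]{HJ}), $(J\otimes1)M=V\Sigma V^T$ with a unitary $V$. Here $\Sigma$ is a direct sum of blocks $(\sigma_j)$, or of blocks $\sigma_j\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Replacing each $\sigma_j\le\eta$ by $1$ gives $(J\otimes1)M'$ with $M'^\sharp=M'$. Put $\Xi=(M-M')/2$.
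\end{proof}

\section{Regularized determinants}\label{s:3}
For a $bn\times bn$ matrix $M$ and $y>0$ define
\[
F_M(y)=\frac1{2n}\log\det(M^*M+y^2),\qquad h_M(y)=yF_M'(y)=\frac1n\Tr\frac{y^2}{M^*M+y^2}.
\]
Let $F_t(y)$, $h_t(y)$ be the same quantities for the operator $\cL(\sqrt t\,x)$, with $\Tr\otimes\tau$ in place of $n^{-1}\Tr$. All these functions are nondecreasing in $y$, and $F=F_1(0+)$. Introduce the Hermitian matrices and the map
\[
B_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad B_k=-\begin{pmatrix}0&A_k\\A_k^*&0\end{pmatrix},\qquad \cS(g)=\sum_{k=1}^mB_kgB_k .
\]
We need three known facts.
\begin{itemize}
\item[(a)] The matrix $\fm=(\mathrm{id}\otimes\tau)\big(B_0\otimes1+\sqrt t\sum_kB_k\otimes x_k-\mathrm iy\big)^{-1}$ is the only solution with $\im\fm>0$ of
\begin{equation}\label{MDE}
\fm=(B_0-\mathrm iy-t\cS(\fm))^{-1}
\end{equation}
(see \cite{HT,HRS}). Note that $h_t(y)=\frac y2\im\Tr\fm$.
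\item[(b)] A linear matrix over the free algebra which does not factor through a smaller size has trivial kernel when evaluated at free semicircular elements \cite[Theorem 1.1]{MSY}. Our pencils do not factor, since they equal $1$ at the origin. Thus $h_t(0+)=0$.
\item[(c)] Functions defined from semialgebraic ones by first order formulas are semialgebraic. A semialgebraic function of $y>0$ tending to $0$ at $0$ is $O(y^c)$, and a positive one is at least $y^C$ near $0$. A semialgebraic family of nonempty sets has a semialgebraic selection. A semialgebraic map on the plane is continuous outside a closed semialgebraic set of dimension at most one. See \cite{BCR,vdD}.
\end{itemize}

\begin{lemma}\label{l:law}
Let $X_1,\dots,X_m$ be Hermitian $n\times n$ matrices whose entries are centered, independent for different unordered pairs, and satisfy (\ref{cov}) with a symmetric matrix $(v_{ij})$ in place of $(s_{ij})$. Put $r_i=\sum_jv_{ij}$ and suppose that, for some $t\in[1/2,1]$ and $\theta\le1$,
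\[
v_{ij}\le\theta,\qquad r_i\le1,\qquad \frac1n\sum_i|r_i-t|\le\theta^{1/2}.
\]
Then for $M=\cL(X)$ and $0<\eta\le1$
\begin{equation}\label{law}
\E|h_M(\eta)-h_t(\eta)|+\E|F_M(\eta)-F_t(\eta)|\le C\theta^{1/4}\eta^{-C}+C\eta^2,
\end{equation}
where $C$ does not depend on $n$.
\end{lemma}

The proof can be found in the Appendix.

Deleting a fraction $\delta$ of the sites changes $t=1$ into $t=1-\delta$. We need to know that the remaining matrix has far fewer than $\delta n$ small singular values. Algebraicity was used for a similar purpose, at fixed $t$, in \cite{ShSk}.

\begin{lemma}\label{l:free}
We have $F>-\infty$ and $F_1(y)\le F+Cy^c$ for $y\le1$. For every integer $a\ge1$ there are $a_1\ge a$ and $c>0$ such that for small $\delta$
\begin{equation}\label{free}
h_{1-\delta}(\delta^{a_1})\le\delta^a,\qquad F_{1-\delta}(\delta^{a_1})\ge F-\delta^c .
\end{equation}
If $A_k$ are continuous semialgebraic functions of a point $z$ of a closed disc, the constants can be chosen independently of $z$.
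\end{lemma}

\begin{proof}
By (a), $h_t(y)$ is a semialgebraic function of $(t,y)$. Then (b) and (c) give $h_1(y)\le Cy^c$ for $y\le1$. Integrating against $dy/y$, we get the first assertion.

The function $\delta\mapsto\sup\{y\le1:h_{1-\delta}(y)\le\delta^a\}$ is semialgebraic, and it is positive by (b). So it exceeds a power of $\delta$, which is the first bound in (\ref{free}).

Let $t=1-\delta$. The resolvent identity gives $|h_t(y)-h_1(y)|\le C\delta/y$. Integration from $y$ to $\infty$ then gives $|F_t(y)-F_1(y)|\le C\delta/y$. For $y=\delta^{1/2}$ we obtain, by monotonicity of $h_t$,
\[
F_t(\delta^{a_1})\ge F_t(y)-h_t(y)\log(y/\delta^{a_1})\ge F-C\delta^{1/2}-C(\delta^{c/2}+\delta^{1/2})\log(1/\delta).
\]
This is the second bound in (\ref{free}), with a smaller $c$.

For a family of pencils, apply the same argument to $\max_zh_t(y)$. This function is semialgebraic, and it tends to $0$ with $y$ by Dini's theorem.
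\end{proof}

\section{Construction of the comparison matrix}\label{s:4}
In this section the pencil is irreducible and has the form provided by Lemma \ref{l:words}. Take $a=3d+3$, let $a_1$ be as in Lemma \ref{l:free}, and set
\begin{equation}\label{par}
\delta=W^{-\gamma},\qquad \eta=\delta^{a_1},\qquad t=1-\delta,
\end{equation}
where the constant $\gamma>0$ is sufficiently small.

Divide $\{1,\dots,L\}$ into intervals with lengths in $[w_0,2w_0)$, where $w_0=\lfloor W/4K\rfloor$. Products of $d$ such intervals are called \emph{cells}. Two cells are \emph{neighbours} if in each coordinate their intervals coincide or are consecutive. Points of neighbouring cells are at distance at most $W/K$.

Next, join the intervals into consecutive groups containing between $\lceil\delta^{-1}\rceil$ and $2\lceil\delta^{-1}\rceil$ of them. If there are too few intervals, take a single group. Products of $d$ groups are called \emph{boxes}. A box $B$ contains at most $C\delta^{-d}$ cells, and its boundary layer satisfies
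\begin{equation}\label{bd}
|\partial B|\le C\delta|B|,\qquad \partial B=\{i\in B:\ |i-j|\le W\text{ for some }j\notin B\}.
\end{equation}

Fix a box $B$. We first restore the variance which leaves it. For $i\in B$ put $\rho_i=\sum_{j\notin B}s_{ij}$, which vanishes outside $\partial B$. For a cell $Q$ put $\rho(Q)=\sum_{i\in Q}\rho_i$. Define
\[
v_{ij}=s_{ij}+\frac{\rho_i\rho_j}{\rho(Q)+W^{1/2}}\quad\text{if $i\ne j$ lie in the same cell $Q\subset B$},
\]
and $v_{ij}=s_{ij}$ for the other $i,j\in B$. Then $v_{ij}\le CW^{-1/2}$. The sums $\hat r_i=\sum_{j\in B}v_{ij}$ do not exceed $1$, and
\begin{equation}\label{rest}
\sum_{i\in Q}(1-\hat r_i)=\sum_{i\in Q}\rho_i\,\frac{W^{1/2}+\rho_i}{\rho(Q)+W^{1/2}}\le W^{1/2}+1\le CW^{-1/2}|Q|.
\end{equation}

Next we reserve a set $T\subset B$ such that
\begin{equation}\label{T}
\frac\delta2|Q|\le|T\cap Q|\le2\delta|Q|\ \text{ for all cells }Q\subset B,\qquad \sum_{i\in B}\Big|\sum_{j\in T}v_{ij}-\delta\hat r_i\Big|\le CW^{-1/4}|B|.
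\end{equation}
To see that it exists, include each site in $T$ independently with probability $\delta$. By Chebyshev's inequality, the first condition fails with probability at most $C\delta^{-d-1}W^{-1}$. Each sum $\sum_{j\in T}v_{ij}$ has mean $\delta\hat r_i$ and variance at most $CW^{-1/2}$, so the second condition holds with probability at least $1/2$.

Fix one such deterministic $T$, and put
\[
B'=B\setminus T,\qquad R_B=\partial B\cup T,\qquad\text{so that}\quad |R_B|\le C\delta|B| .
\]
Call a pair \emph{inner} if both of its sites are in $B\setminus R_B$, and use the same word for the variables attached to it. For inner pairs $v_{ij}=s_{ij}$.

Define matrices $\hat X_k$ on $B'$ as follows. On inner pairs they coincide with $X_k$. On the other pairs they are given by the formulas for $X_k$, with $v_{ij}$ in place of $s_{ij}$ and with signs $\pm1$ in place of the variables $\xi$. We say that $B$ is \emph{good} if for some choice of these signs the matrix $M=\cL(\hat X)$ satisfies
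\begin{equation}\label{good}
h_M(\eta)\le2\delta^a,\qquad F_M(\eta)\ge F_t(\eta)-\delta^a .
\end{equation}
This event depends only on the inner variables of $B$.

Choose the signs independently at random. By (\ref{rest}) and (\ref{T}), Lemma \ref{l:law} applies to $\hat X$ with $\theta=CW^{-1/2}$. Together with (\ref{free}) and Markov's inequality, it gives
\begin{equation}\label{bad}
\PP\{B\text{ is not good}\}\le C\delta^{-a}(W^{-1/8}\eta^{-C}+\eta^2)\le\delta^2
\end{equation}
if $\gamma$ is small enough.

\begin{proposition}\label{p:box}
Let $B$ be good. One can assign complex values, bounded by $W^C$, to the non-inner variables attached to pairs in $B$, so that the resulting matrices $X^B_k$ on $B$ satisfy
\[
\log|\det\cL(X^B)|\ge|B|(F-C\delta^c).
\]
\end{proposition}

The proof rests on an identity which replaces one matrix element by a path. For two sites $u\ne u'$, call $f=(e_u+\mathrm ie_{u'})/\sqrt2$ a \emph{node}. The vectors $f,\bar f$ form an orthonormal basis of $\mathbb C^{\{u,u'\}}$.

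\begin{lemma}\label{l:path}
Let $M$ act in $\mathbb C^b\otimes\mathbb C^V$, and let $f_0,f_{r+1}\in\mathbb C^V$. Let $f_1,\dots,f_r$ be nodes built on $2r$ distinct sites outside $V$, and denote by $M\oplus1$ the extension of $M$ by the identity on these sites. Then for any $Z_s,Z_s'\in M_b(\mathbb C)$
\begin{multline}\label{path}
\det\Big(M-Z_0\cdots Z_r\otimes f_0f_{r+1}^*-Z_r'\cdots Z_0'\otimes(f_0f_{r+1}^*)^T\Big)\\
=\det\Big(M\oplus1-\sum_{s=0}^rZ_s\otimes f_sf_{s+1}^*-\sum_{s=0}^rZ_s'\otimes(f_sf_{s+1}^*)^T\Big).
\end{multline}
\end{lemma}

\begin{proof}
There is nothing to prove for $r=0$. For $r\ge1$, note that $(f_sf_{s+1}^*)^T=\bar f_{s+1}\bar f_s^{\,*}$. In the basis $f_1,\dots,f_r,\bar f_r,\dots,\bar f_1$, the block of the right-hand matrix corresponding to the new sites is $1-\mathcal N$. Here $\mathcal N$ is strictly upper triangular and does not connect the $f_s$ with the $\bar f_s$. This block has determinant $1$. Expanding $(1-\mathcal N)^{-1}$ in a finite geometric series, we find that its Schur complement is the matrix on the left.
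\end{proof}

\begin{proof}[Proof of Proposition \ref{p:box}]
Take signs for which (\ref{good}) holds. The number of singular values of $M$ not exceeding $\eta$ is
\begin{equation}\label{n0}
n_0\le2|B'|h_M(\eta)\le C\delta^{a-d}W^d .
\end{equation}
For $\sigma>\eta$ we have $\log\sigma\ge\frac12\log(\sigma^2+\eta^2)-\eta^2/(\sigma^2+\eta^2)$. For $\sigma\le\eta$ the right-hand side of this inequality is negative. Hence the matrix $\Xi$ of Lemma \ref{l:svd} satisfies
\begin{equation}\label{rep}
\log|\det(M-\Xi-\Xi^\sharp)|\ge|B'|\big(F_M(\eta)-h_M(\eta)\big)\ge|B|(F-C\delta^c),
\end{equation}
where we used (\ref{good}), (\ref{free}) and (\ref{T}). It remains to write this determinant in the form $\det\cL(X^B)$.

Split the singular vectors of $\Xi$ according to their coordinates in $\mathbb C^b$ and according to the cells. This represents $\Xi$ as a sum of at most $Cn_0\delta^{-2d}$ terms $Z\otimes fg^*$. Here $Z$ is a matrix unit, $\|f\|,\|g\|\le1$, and each of $f,g$ is supported in a single cell. We apply Lemma \ref{l:path} in two rounds, always building the nodes on sites of $T$ which have not been used before.

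In the first round we shorten the terms. For each $Z\otimes fg^*$, join the cell of $f$ to the cell of $g$ by a chain $Q_1,\dots,Q_r$ of neighbouring cells of $B$, with $1\le r\le C/\delta$. Take a node $f_s$ in each $Q_s$, and apply (\ref{path}) with
\[
f_0=f,\quad f_{r+1}=g,\quad Z_0=Z,\quad Z_1=\dots=Z_r=1,\quad Z_s'=Z_s^\sharp .
\]
In both cases (I) and (II) we have $Z_r'\cdots Z_0'=Z^\sharp$. After this round, the perturbation is a sum of at most $Cn_0\delta^{-2d-1}$ terms
\begin{equation}\label{link}
Z\otimes fg^*+Z^\sharp\otimes(fg^*)^T .
\end{equation}
Now $Z$ is a matrix unit or $1$. The vectors $f,g$ have disjoint supports in neighbouring cells, and at least one of them is a node.

In the second round we expand each term (\ref{link}) in words. By Lemma \ref{l:words}, $(Z,Z^\sharp)=\sum_wc_w(w(A),\tilde w(A))$, with at most $C$ words of length at most $2b^2$ and with $|c_w|\le C$. For every $w=k_0\dots k_r$ in this sum, apply (\ref{path}) with
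\[
f_0=c_wf,\quad f_{r+1}=g,\quad Z_s=A_{k_s},\quad Z_s'=\varepsilon_{k_s}A_{k_s},
\]
taking the nodes in the cell of $f$.

By (\ref{n0}), the two rounds use at most
\[
Cn_0\delta^{-2d-1}\le C\delta^{a-3d-1}W^d=C\delta^2W^d
\]
sites in total. By (\ref{T}), each single cell contains more sites of $T$ than this. So the nodes can always be chosen.

Extend $\hat X_k$ by zero to $B$, and extend the matrix just constructed by the identity on the unused sites of $T$. The result is $\cL(X^B)$ with
\[
X_k^B=\hat X_k+U_k+\varepsilon_kU_k^T,
\]
and its determinant is the one in (\ref{rep}). The entries of $U_k$ are bounded by $W^C$. They vanish unless $i\ne j$ lie in neighbouring cells and one of $i,j$ belongs to $T$. By (V), the entries of $X^B_k$ on such pairs are attained for values of the variables bounded by $W^C$. On the other pairs meeting $T$ we set the variables equal to zero.

On a non-inner pair in $B'$ with $s_{ij}>0$, the required values are $\pm(v_{ij}/s_{ij})^{1/2}$. They are bounded by $W^C$, because $v_{ij}\ne s_{ij}$ only for distinct sites of one cell. If $s_{ij}=0$, then $v_{ij}=0$ and there is nothing to assign. The inner variables have not been changed.
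\end{proof}

\section{Proofs of Theorems \ref{t:1}, \ref{t:2}}\label{s:5}
We begin with the precise form of (\ref{idea}). It is an elementary substitute for the inequality of Carbery and Wright \cite{CW}, valid under (\ref{xi}).

\begin{lemma}\label{l:anti}
Let $\Phi$ be a polynomial in independent variables satisfying (\ref{xi}). Suppose that the variables are divided into $n\ge1$ groups of size at most $W^{C_0}$, and that the degree of $\Phi$ in each group is at most $D$. Then for every complex vector $x$ with coordinates bounded by $W^{C_0}$
\[
\PP\big\{|\Phi(\xi)|<W^{-C_1n}|\Phi(x)|\big\}\le W^{-n},
\]
where $C_1$ depends only on $C_0,D,K$.
\end{lemma}

\begin{proof}
Put $\kappa=1/(2K)$. By (\ref{xi}), for every $\lambda\in\mathbb C$
\[
\E|\xi-\lambda|^{-\kappa}\le1+W^K\int_1^\infty u^{-2}\,du\le2W^K .
\]
Let $\Psi\not\equiv0$ be a polynomial of degree at most $D$ in the variables of one group. The laws have no atoms, so $\Psi(\xi)\ne0$ almost surely. As a function of $\xi_j$, the ratio $\partial_j\Psi/\Psi$ is a sum of at most $D$ fractions $(\xi_j-\lambda)^{-1}$. Hence $\E|\partial_j\Psi/\Psi|^\kappa\le2DW^K$.

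Consider Taylor's formula
\[
\frac{\Psi(x)}{\Psi(\xi)}=\sum_{|\alpha|\le D}\frac{\partial^\alpha\Psi(\xi)}{\Psi(\xi)}\,\frac{(x-\xi)^\alpha}{\alpha!}.
\]
It has at most $W^C$ terms. Up to the factor $1/\alpha!$, each nonzero term is a product of at most $D$ logarithmic derivatives of nonzero polynomials and at most $D$ differences $x_j-\xi_j$. With $\beta=\kappa/(2D)$, H\"older's inequality gives
\begin{equation}\label{one}
\E|\Psi(x)/\Psi(\xi)|^\beta\le W^C,
\end{equation}
uniformly in the coefficients of $\Psi$.

We may assume that $\Phi(x)\ne0$. Let $\Phi_j$ be the value of $\Phi$ when the first $j$ groups are taken from $x$ and the others from $\xi$. Then $\Phi_j\ne0$ almost surely, and $\Phi_j/\Phi_{j-1}$ depends only on the groups $j,\dots,n$. Integrate over the groups in the order $1,2,\dots,n$, using (\ref{one}) at each step. We get $\E|\Phi_n/\Phi_0|^\beta\le W^{Cn}$, and Markov's inequality finishes the proof.
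\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
The finiteness of $F$ was shown in Lemma \ref{l:free}. According to Section \ref{s:2}, we may take the pencil irreducible and in the form of Lemma \ref{l:words}.

For the upper bound apply Lemma \ref{l:law} on the whole of $\Lambda$, with $t=1$, $\theta=K/W$ and $\delta$ in place of $\eta$. If $\gamma$ is small, then with probability at least $1-C\delta$
\begin{equation}\label{up}
N^{-1}\log|\det\cL(X)|\le F_{\cL(X)}(\delta)\le F_1(\delta)+\delta\le F+C\delta^c .
\end{equation}

For the lower bound, fix a family $\mathcal B$ of boxes of total volume at most $\delta N$. Let $\mathcal E_{\mathcal B}$ be the event that all the other boxes are good, and put
\[
R=\bigcup_{B\in\mathcal B}B\ \cup\bigcup_{B\notin\mathcal B}R_B,\qquad |R|\le C\delta N .
\]
Condition on the variables attached to the pairs which do not meet $R$. If such a pair has $s_{ij}>0$, then it is an inner pair of a box outside $\mathcal B$, by the definition of $\partial B$. The event $\mathcal E_{\mathcal B}$ is determined by the conditioning.

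Assign each of the remaining variables with $s_{ij}>0$ to a site of $R$ belonging to its pair. This gives $|R|$ groups of size at most $CW^d$. The group of a site $i$ enters only $b$ rows and $b$ columns of $\cL(X)$. So $\Phi=\det\cL(X)$ has degree at most $2b$ in each group.

On $\mathcal E_{\mathcal B}$ we choose $x$ as follows. The variables attached to pairs joining different boxes, or lying in a box of $\mathcal B$, are set equal to zero. In each of the other boxes we use the values given by Proposition \ref{p:box}. Then $\cL$ becomes block diagonal, with identity blocks for $B\in\mathcal B$. Therefore $\log|\Phi(x)|\ge N(F-C\delta^c)$, and Lemma \ref{l:anti} yields
\[
\PP\Big(\mathcal E_{\mathcal B}\cap\big\{N^{-1}\log|\det\cL(X)|<F-C\delta^c-C\delta\log W\big\}\Big)\le W^{-|R|}.
\]
Let $n_*\ge1$ be the number of boxes. Every box meets $R$, so $|R|\ge n_*$. The sum of the last bound over all $\mathcal B$ is thus at most $(2/W)^{n_*}\le2/W$.

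Finally, by (\ref{bad}) and Markov's inequality, the boxes which are not good have total volume at most $\delta N$ with probability at least $1-\delta$. In that case one of the events $\mathcal E_{\mathcal B}$ occurs. Together with (\ref{up}), this proves (\ref{main}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Regard $P_N$ as a polynomial in $X_1,\dots,X_m$. After a shift of $z$ we may assume that it has no constant term. Put $u_N(z)=N^{-1}\log|\det(z-P_N)|$.

We use the usual linearization. Start with one index $0$. For each monomial $\lambda X_{k_0}\cdots X_{k_r}$ of $P_N$, introduce new indices $\alpha_1,\dots,\alpha_r$ and put $\alpha_0=\alpha_{r+1}=0$. For $z\ne0$, add $\lambda/z$ to the entry $(\alpha_0,\alpha_1)$ of $A_{k_0}$, and add $1$ to the entry $(\alpha_s,\alpha_{s+1})$ of $A_{k_s}$ for $1\le s\le r$. Denote the resulting pencil by $\cL_z$.

The block of $\cL_z(X)$ on the new indices is triangular with identity on the diagonal, and its Schur complement is $1-P_N/z$. The same is true with $x_k$ in place of $X_k$. Hence
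\begin{equation}\label{lin}
u_N(z)=\log|z|+N^{-1}\log|\det\cL_z(X)|,\qquad U(z)=\log|z|+(\Tr\otimes\tau)\log|\cL_z(x)|.
\end{equation}
By Proposition \ref{p:main}, $u_N(z)\to U(z)$ in probability for each $z\ne0$.

On the circle $|z|=1$, (\ref{lin}) and the inequality of arithmetic and geometric means give
\[
u_N(z)\le\frac b2\log\Big(C+\frac CN\sum_k\Tr X_k^2\Big).
\]
The mean of $u_N$ over this circle equals $\int\log^+|\lambda|\,d\mu_N(\lambda)$, so the latter integral has bounded expectation. For any disc $\mathcal D$ we have $\|\log|\cdot-\lambda|\|_{L^2(\mathcal D)}\le C(1+\log^+|\lambda|)$. By Minkowski's inequality
\begin{equation}\label{L2}
\E\|u_N-U\|_{L^2(\mathcal D)}\le C .
\end{equation}
For $\epsilon>0$ let $\omega_\epsilon$ be the area of the set $\{z\in\mathcal D:|u_N(z)-U(z)|>\epsilon\}$. Then
\begin{equation}\label{L1}
\|u_N-U\|_{L^1(\mathcal D)}\le C\epsilon+\omega_\epsilon^{1/2}\|u_N-U\|_{L^2(\mathcal D)} .
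\end{equation}
By dominated convergence $\E\omega_\epsilon\to0$. Thus $u_N\to U$ in $L^1(\mathcal D)$ in probability. For $f\in C^2(\mathbb C)$ supported in $\mathcal D$,
\begin{equation}\label{Gir}
\int f\,d\mu_N-\int f\,d\mu_\infty=\frac1{2\pi}\int\Delta f(z)\,(u_N(z)-U(z))\,d^2z .
\end{equation}
Since $\mu_\infty$ is a probability measure, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
For each $z\ne0$, the reduction of Section \ref{s:2} applied to $\cL_z$ involves the following data:
\begin{itemize}
\item a similarity transformation and the sizes of the diagonal blocks;
\item for each nonzero block, the alternative (I) or (II) and the matrix $J$;
\item for each nonzero block, the coefficients $c_w$ which represent the pairs $(Z,Z^\sharp)$ for the matrix units $Z$ by words of length at most $2b^2$.
\end{itemize}
These data are subject to finitely many semialgebraic conditions. By (c) they can be chosen as semialgebraic functions of $z$. They are then continuous outside a closed semialgebraic set $\Gamma\ni0$ of dimension at most one.

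On a closed disc $\mathcal D$ disjoint from $\Gamma$, the discrete data are constant and the other data are bounded. The constants in the proof of Proposition \ref{p:main} depend on the pencil only through these bounds and through the constants of Lemma \ref{l:free}, which are also uniform on $\mathcal D$. Hence (\ref{main}) holds for $\cL_z$ uniformly in $z\in\mathcal D$.

Taking $\epsilon=W^{-c}$, we get $\E\omega_\epsilon\le CW^{-c}$. By (\ref{L2}) and Markov's inequality, with probability at least $1-CW^{-c/8}$
\[
\omega_\epsilon\le W^{-c/2},\qquad \|u_N-U\|_{L^2(\mathcal D)}\le W^{c/8}.
\]
Now (\ref{L1}) and (\ref{Gir}) imply (\ref{loc}) with a smaller $c$.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{l:law}]
We follow the standard approach based on the matrix Dyson equation (cf.\ \cite{HRS,AEK}), measuring the distance to $\fm$ in the mean over the sites. Fix $y\in[\eta,\eta^{-1}]$ and put
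\[
H=B_0\otimes1+\sum_kB_k\otimes X_k,\qquad G=(H-\mathrm iy)^{-1},\qquad\text{so that}\quad h_M(y)=\frac y{2n}\im\Tr G .
\]
We regard $H$ and $G$ as $n\times n$ matrices with $2b\times2b$ blocks. Let $G^{(i)}$ be the resolvent with the site $i$ removed, extended by zero. Then
\[
G_{ii}^{-1}=H_{ii}-\mathrm iy-\sum_{j,l\ne i}H_{ij}G^{(i)}_{jl}H_{li}.
\]
Given $G^{(i)}$, the last sum has mean $\sum_jv_{ij}\cS(G^{(i)}_{jj})$ by (\ref{cov}). Its variance is at most
\[
C\sum_{j,l}v_{ij}v_{il}\|G^{(i)}_{jl}\|^2\le C\theta y^{-2}.
\]
The matrix $G-G^{(i)}$ has rank at most $2b$ and norm at most $2/y$, so $\sum_j\|G_{jj}-G^{(i)}_{jj}\|\le C/y$. Also $\E\|H_{ii}-B_0\|^2\le C\theta$. Consequently, if we define
\[
\Theta_i(g)=\Big(B_0-\mathrm iy-\sum_jv_{ij}\cS(g_j)\Big)^{-1},\qquad g_i=\Theta_i\big((G_{jj})_j\big),\qquad g_i'=\Theta_i(g),
\]
then $\E\|G_{ii}^{-1}-g_i^{-1}\|\le C\theta^{1/2}\eta^{-1}$.

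For any arguments with $\|g_j\|\le1/y$ and $\im g_j\ge0$ we have
\begin{equation}\label{Im}
\|\Theta_i\|\le\frac1y,\qquad\|\Theta_i^{-1}\|\le\frac C\eta,\qquad \im\Theta_i=\Theta_i\Big(y+\sum_jv_{ij}\cS(\im g_j)\Big)\Theta_i^*\ge c\eta^3 .
\end{equation}
The resolvent identity now gives
\begin{equation}\label{close}
\E\|G_{ii}-g_i\|+\E\|g_i-g_i'\|\le C\theta^{1/2}\eta^{-5}.
\end{equation}
By (\ref{MDE}), the matrix $\fm$ obeys the same bounds as $\Theta_i$ in (\ref{Im}). Moreover, $q=\im\fm$ satisfies
\begin{equation}\label{gap}
t\,\fm^*\cS(q)\fm=q-y\,\fm^*\fm\le(1-c\eta^4)q .
\end{equation}

On the set $\{g:\|g\|\le\eta^{-1},\ \im g\ge c\eta^3\}$, which contains all $g_i$ and $g_i'$, consider the function
\[
\phi(g)=\big\|(\im g)^{-1/2}(g-\fm)q^{-1/2}\big\|^2 .
\]
It is bounded and Lipschitz, with both constants at most $C\eta^{-C}$. By its definition,
\[
\begin{pmatrix}\im g_j&g_j-\fm\\(g_j-\fm)^*&\phi(g_j)\,q\end{pmatrix}\ge0 .
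\]
Apply $\cS$ to each block and sum with the weights $v_{ij}$. Then multiply by $\mathrm{diag}(g_i',\fm^*)$ on the left and by its adjoint on the right. These operations preserve positivity. In view of (\ref{Im}) and (\ref{gap}), the matrix $D_i=g_i'\sum_jv_{ij}\cS(g_j-\fm)\,\fm$ therefore satisfies
\[
\big\|(\im g_i')^{-1/2}D_i\,q^{-1/2}\big\|^2\le\frac{1-c\eta^4}t\sum_jv_{ij}\phi(g_j).
\]
By (\ref{MDE}) we have $g_i'-\fm=D_i+(r_i-t)g_i'\cS(\fm)\fm$. Hence
\[
\phi(g_i)\le\frac{1-c\eta^4}t\sum_jv_{ij}\phi(g_j)+C\eta^{-C}\big(|r_i-t|+\|g_i-g_i'\|\big).
\]
Sum over $i$, using $\sum_iv_{ij}=r_j\le t+|r_j-t|$, and apply (\ref{close}). We obtain
\[
\frac1n\sum_i\E\phi(g_i)\le C\theta^{1/2}\eta^{-C}.
\]
Since $\|g_i-\fm\|^2\le\eta^{-2}\phi(g_i)$, this and (\ref{close}) imply
\[
\E|h_M(y)-h_t(y)|\le C\theta^{1/4}\eta^{-C},\qquad \eta\le y\le\eta^{-1}.
\]
This is the required bound for $h_M$. To get the bound for $F_M$, integrate it against $dy/y$ over $[\eta,\eta^{-1}]$. At the upper end
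\[
0\le F_M(\eta^{-1})-b\log\eta^{-1}\le\frac{\eta^2}{2n}\Tr M^*M ,
\]
and the expectation of the right-hand side is at most $C\eta^2$. The same bound holds for $F_t$, and (\ref{law}) follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AEK} Ajanki, O., Erd\H os, L., Kr\"uger, T.: Stability of the matrix Dyson equation and random matrices with correlations. Probab. Theory Relat. Fields 173 (2019)
\bibitem{Au} Au, B.: Traffic distributions of random band matrices. Electron. J. Probab. 23 (2018)
\bibitem{BBH} Bandeira, A., Boedihardjo, M., van Handel, R.: Matrix concentration inequalities and free probability. Invent. Math. 234 (2023)
\bibitem{BSS} Belinschi, S., \'Sniady, P., Speicher, R.: Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method. Linear Algebra Appl. 537 (2018)
\bibitem{BCR} Bochnak, J., Coste, M., Roy, M.-F.: Real Algebraic Geometry. Springer (1998)
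\bibitem{Br} Brown, L.G.: Lidskii's theorem in the type II case. In: Geometric Methods in Operator Algebras (Kyoto, 1983). Longman (1986)
\bibitem{CW} Carbery, A., Wright, J.: Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. Math. Res. Lett. 8 (2001)
\bibitem{CKMYZ} Collins, B., Kitagawa, Y., Miyagawa, A., Yuan, W., Zhong, P.: Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785
\bibitem{CGH} Cook, N., Guionnet, A., Husson, J.: Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. Ann. Inst. H. Poincar\'e Probab. Statist. 58 (2022)
\bibitem{vdD} van den Dries, L.: Tame Topology and O-minimal Structures. Cambridge Univ. Press (1998)
\bibitem{FK} Fuglede, B., Kadison, R.: Determinant theory in finite factors. Ann. of Math. 55 (1952)
\bibitem{HT} Haagerup, U., Thorbj\o rnsen, S.: A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. Ann. of Math. 162 (2005)
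\bibitem{H:block} Han, Y.: Circular law for non-Hermitian block band matrices with slowly growing bandwidth. arXiv:2511.01744
\bibitem{H:Gin} Han, Y.: Brown measure convergence for the spectrum of polynomials in Ginibre matrices. arXiv:2606.01664
\bibitem{H:opt} Han, Y.: The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law. arXiv:2609.01295
\bibitem{H:adj} Han, Y.: Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints. arXiv:2611.20657
\bibitem{HRS} Helton, J.W., Rashidi Far, R., Speicher, R.: Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. Int. Math. Res. Not. (2007)
\bibitem{HJ} Horn, R., Johnson, C.: Matrix Analysis, 2nd ed. Cambridge Univ. Press (2013)
\bibitem{JJLO} Jain, V., Jana, I., Luh, K., O'Rourke, S.: Circular law for random block band matrices with genuinely sublinear bandwidth. J. Math. Phys. 62 (2021)
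\bibitem{MSY} Mai, T., Speicher, R., Yin, S.: The free field: realization via unbounded operators and Atiyah property. J. Funct. Anal. 285 (2023); arXiv:1905.08187
\bibitem{NO} Nguyen, H., O'Rourke, S.: The elliptic law. Int. Math. Res. Not. (2015)
\bibitem{OS} O'Rourke, S., Soshnikov, A.: Products of independent non-Hermitian random matrices. Electron. J. Probab. 16 (2011)
\bibitem{ShSk} Shlyakhtenko, D., Skoufranis, P.: Freely independent random variables with non-atomic distributions. Trans. Amer. Math. Soc. 367 (2015)
\bibitem{Sn} \'Sniady, P.: Random regularization of Brown spectral measure. J. Funct. Anal. 193 (2002)
\bibitem{TV} Tao, T., Vu, V.: Random matrices: universality of ESDs and the circular law (with an appendix by M. Krishnapur). Ann. Probab. 38 (2010)
\bibitem{Ti} Tikhomirov, K.: On pseudospectrum of inhomogeneous non-Hermitian random matrices. arXiv:2307.08211
\end{thebibliography}

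\end{document}
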